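# The Krein–Milman property does not imply the Radon–Nikodým property for closed bounded convex sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a closed bounded convex subset $K$ of a separable Banach space that fails the Radon–Nikodým property, although Choquet's theorem holds in every closed convex subset of $K$. In particular, $K$ has the Krein–Milman property. This answers Diestel's problem negatively in its form for convex sets, and shows that Edgar's noncompact Choquet theorem for such sets has no converse.

## 1. Introduction

Let $K$ be a separable closed bounded convex subset of a real Banach space. Consider three properties.

- **RNP** (Radon–Nikodým property): every martingale with values in $K$ converges almost surely in norm. See [Bo] for equivalent definitions.
- **IRP** (integral representation property): for every closed convex $C\subset K$, each point of $C$ is the barycentre of a Borel probability carried by the set $\operatorname{ext}C$ of extreme points.
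- **KMP** (Krein–Milman property): every closed convex $C\subset K$ equals $\overline{\operatorname{conv}}\operatorname{ext}C$.

Cassese [C, Corollary 3] proved a Choquet theorem without compactness by allowing finitely additive measures. It shows that $x$ is the barycentre of a finitely additive probability on $\operatorname{ext}C$ exactly when $x\in\overline{\operatorname{conv}}\operatorname{ext}C$. Thus KMP is the finitely additive version of IRP. The countably additive theorem is due to Edgar [E] (see also [Bo]), and gives
$$\mathrm{RNP}\Rightarrow\mathrm{IRP}\Rightarrow\mathrm{KMP}.$$

Is RNP necessary for either kind of representation? Whether KMP implies RNP is a problem that goes back to Diestel in 1973. It has been posed both for whole spaces and for convex sets [AD2, PP]; see [LM, Al] for its recent status.

The known results are positive.

- For spaces, KMP implies RNP for duals (Huff–Morris [HM]), Banach lattices (Bourgain–Talagrand [BT]), and spaces isomorphic to their squares (Schachermayer [S1]).
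- For sets, it does so for strongly regular sets and subsets of spaces with an unconditional basis (Schachermayer [S2]), subsets of the positive cone of $L^1$ (Argyros–Deliyanni [AD1]), and subsets of $C(\omega^{\omega^k})$ (Pavlakos–Petrakis [PP]).

In incomplete normed spaces there are counterexamples [L].

**Theorem.** *There are a separable Banach space $X$ and a closed bounded convex set $K\subset X$ that has IRP, and hence KMP, but fails RNP.*

This settles the problem for convex sets. We do not claim that $X$ itself has KMP, and the problem for whole spaces is not decided here.

**Outline.** The set $K$ consists of probability measures on the Cantor set. A splitting $x=\frac12(x+z)+\frac12(x-z)$ inside $K$ therefore has the form $z=hx$ for a bounded function $h$. The proof plays two facts against each other.

1. If a dyadic martingale in $K$ diverges, then multiplication by some product of its densities is discontinuous along mean-zero perturbations of its starting point (Sections 3–5). This is what the norm is designed to achieve.
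2. Every point of a closed convex $C\subset K$ is the mean of a random point at which all such multiplications are continuous (Section 6).

Martingales started at that random point must then converge, and a greedy one converges to extreme points (Section 7).

The coding in the norm comes from Maurey–Rosenthal [MR] and Gowers–Maurey [GM]. Coding averages is in the spirit of Argyros–Motakis [AM]. The use of martingales to reach extreme points is Edgar's idea.

## 2. The space

Let $D$ be the tree of finite $0$–$1$ words, ordered by extension $\preceq$. The *level* of $t\in D$ is its length $|t|$. Let $\Delta=\{0,1\}^{\mathbb N}$, with cylinders $[t]$.

We identify a finite signed measure $\nu$ on $\Delta$ with the vector $(\nu[t])_{t\in D}\in\mathbb R^D$. Its total variation norm is $\|\nu\|_{\rm var}$. The set of probabilities is $\mathcal P$. The topology of coordinatewise convergence is denoted by $w$; on $\mathcal P$ it is the weak\* topology.

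For an interval $I$ of nonnegative integers, $Ix$ is the restriction of $x\in\mathbb R^D$ to the levels in $I$. Put $P_nx=[0,n]x$ and $Q_nx=x-P_nx$. For finitely supported $f$, write
$$\langle f,x\rangle=\sum_t f(t)x(t),\qquad \hat f(t)=\sum_{s\preceq t}f(s)\quad(t\in D\cup\Delta).$$
Then $\langle f,\nu\rangle=\int\hat f\,d\nu$. Define
$$M(x)=\sup\{|\langle f,Ix\rangle| : I\text{ an interval},\ |\hat f|\le1\text{ on }D\}.$$
If $|\hat f|\le 1$, then $|\widehat{If}|\le2$. Hence $M(\nu)\le2\|\nu\|_{\rm var}$, and $M(d_t)\le2$ for the indicator $d_t$ of $\{s:s\preceq t\}$.

### Packets

A *packet* $\Phi$ consists of:

- a nonempty finite interval $(n,n']$, called its *range*, where $n\ge0$ is its *base*;
- a finite family $(\varphi_\alpha)$ of rational vectors supported on the levels in the range;
- for each $\alpha$, a set $R_\alpha$ of nodes of level $n$, called *roots*, such that every node in the support of $\varphi_\alpha$ extends a node of $R_\alpha$.

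Its *width* is $\max_\alpha|R_\alpha|$. Its seminorm and its *height* are
$$\Phi(x)=\sum_\alpha|\langle\varphi_\alpha,x\rangle|,\qquad H_\Phi(t)=\sum_\alpha|\hat\varphi_\alpha(t)|=\Phi(d_t).$$
For measures $\nu$,
$$\Phi(\nu)\le\int H_\Phi\,d|\nu|.\tag{1}$$
The range of a sequence of packets is the smallest interval containing their ranges. Objects are *successive* if each range lies entirely before the next.

### The norms

Put
$$r_0=m_1=1,\qquad r_j=2^jr_{j-1}^{\,j},\qquad m_{j+1}=m_jr_j\quad(j\ge1).$$
Then $r_j\ge j$, $m_j\to\infty$, and $\sum_j r_{j-1}^k/r_j<\infty$ for every $k$.

There are countably many tuples $(k,N,B_1,\dots,B_n)$, where $k,n\ge0$, $N\ge1$, and each $B_i$ is a finite sequence of finite sequences of packets. Fix an injection $\sigma$ of these tuples into the positive integers such that $\sigma(k,N,\dots)\ge N$ and $\sigma$ increases when a term is appended.

We define norms on $\mathbb R^D$, with the value $\infty$ allowed. Let $\|x\|_0=\sup_t|x(t)|$. Given $\|\cdot\|_k$, we make the following definitions.

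- A *$k$-packet* is a packet of width at most $2^{k+1}$ with $\Phi(x)\le\|x\|_k$ for all $x$. It is *narrow* if its width is at most $2^k$.
- A *$k$-window of size $r$* is a nonempty sequence $W$ of at most $r$ successive $k$-packets $\Phi_l$ with $\sum_lH_{\Phi_l}\le1$ on $D$. Put $W(x)=\sum_l\Phi_l(x)$.
- A *$k$-stage of type $j$* is a sequence $B$ of $m_j$ successive $k$-windows of size $r_j$. Let $B(x)$ be the average of their values at $x$.
- A *$k$-special sequence of length $N$* is a sequence $S=(B_1,\dots,B_N)$ of successive $k$-stages in which $B_n$ has type $\sigma(k,N,B_1,\dots,B_{n-1})$. Put $S(x)=N^{-1}\sum_nB_n(x)$.

Now set
$$\|x\|_{k+1}=\max\Big(\|x\|_k,\ \sup_{S,I}S(Ix)\Big),\qquad \|x\|=\sum_{k\ge0}2^{-k-1}\|x\|_k,$$
where $S$ runs over $k$-special sequences and $I$ over intervals.

All these norms are $w$-lower semicontinuous, and restriction to an interval does not increase them. If $W$ is a window with range $I_W$, the height condition gives
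$$W(x)\le M(I_Wx).\tag{2}$$
Hence $\|x\|_k\le M(x)$. In particular, for every measure $\nu$ and every $k$-packet $\Phi$,
$$\|\nu\|_k\le2\|\nu\|_{\rm var},\qquad\|\nu\|\le2\|\nu\|_{\rm var},\qquad H_\Phi\le2.\tag{3}$$

Define
$$X=\{x:\|x\|<\infty,\ \|Q_nx\|\to0\},\qquad K=\mathcal P\cap X.$$
The norm is lower semicontinuous and dominates $\|\cdot\|_0$. So $X$ is a separable Banach space, and $K$ is closed, bounded and convex. Put $\tau_k(\nu)=\lim_n\|Q_n\nu\|_k$. By (3), a measure $\nu$ lies in $X$ if and only if $\tau_k(\nu)=0$ for all $k$. We shall also use the norms on measures outside $X$.

**Lemma 1.** *$K$ fails RNP.*

*Proof.* A given level meets at most one packet of a special sequence. By induction, $\|x\|_k=\|x\|_0$ whenever $x$ is supported on one level.

Let $\lambda_t$ be the uniform probability on $[t]$. Its restriction to level $n\ge|t|$ has norm $2^{|t|-n}$, so $\lambda_t\in K$. Moreover $\lambda_t=\frac12(\lambda_{t0}+\lambda_{t1})$ and $\|\lambda_{t0}-\lambda_{t1}\|\ge1$. This gives a martingale in $K$ that diverges everywhere. ∎

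**Lemma 2.** *If $\|Q_nx\|_k>\delta>0$, there is a narrow $k$-packet $\Phi$ with base $n$ and $\Phi(x)>3^{-k}\delta$.*

*Proof.* For $k=0$, use one coordinate. Suppose the claim holds for $k$, and let $\|Q_nx\|_{k+1}>\delta$. If $\|Q_nx\|_k>\delta/3$, the induction hypothesis applies.

Otherwise $S(Ix)>\delta$ for some $k$-special $S$ and some interval $I\subset(n,\infty)$. At most two packets of $S$ have ranges that meet $I$ without lying in $I$, and each contributes at most $\delta/3$. Collect the functionals of the packets whose ranges lie in $I$, multiplied by their weights in $S$. Replace their roots by their initial segments of length $n$. The resulting packet has width at most $2^{k+1}$, is dominated by $S$, and has value greater than $\delta/3$ at $x$. ∎

## 3. An upper estimate

Let $S$ be a special sequence of length $N$, with types $N\le j_1<\dots<j_N$. A vector $u$ has *shape $S$* if
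$$u=\sum_{n=1}^Nu_n,\qquad u_n=\frac1{r_{j_n}}\sum_{b=1}^{m_{j_n}r_{j_n}}u_{n,b},\qquad M(u_{n,b})\le1,$$
where the $u_{n,b}$ are supported on nonempty finite intervals $J_{n,b}$ of levels, successive in lexicographic order.

**Lemma 3.** *Along any sequence of such pairs $(S,u)$ with $N\to\infty$ and $S(u)\to0$, we have $\|u\|_k\to0$ for every $k$.*

*Proof.* For an interval $I$, let $c_n(I)$ be the number of $b$ with $J_{n,b}\subset I$. Put
$$\ell_n(I)=\frac{c_n(I)}{Nm_{j_n}r_{j_n}},\qquad \ell(I)=\sum_n\ell_n(I)\le1,\qquad e_k(I)=\sum_{n:\,Iu_n\ne0}\frac{r_{j_n-1}^k}{r_{j_n}}.$$
Write $e_k=e_k([0,\infty))$. Then $e_k\to0$ as $N\to\infty$.

Let $B$ be a stage of type $i$. An interval partially covers at most two of the $J_{n,b}$. Applying (2) to each window therefore gives
$$B(Iu_n)\le\frac{c_n(I)+2m_i}{m_ir_{j_n}}\le
\begin{cases}3/r_{j_n}&\text{if }i>j_n,\\ N\ell_n(I)+2/r_{j_n}&\text{if }i=j_n.\end{cases}\tag{4}$$

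*Step 1.* We show that, with $C_k=1+5k$,
$$\|Iu\|_k\le C_k\big(\ell(I)+e_k(I)\big).\tag{5}$$
This is clear for $k=0$. Assume it for $k$, and let $B$ be a $k$-stage of type $i$.

Let $I'$ be the part of $I$ after all $J_{n,b}$ with $j_n\le i$, so that $I'u=\sum_{j_n>i}Iu_n$. The stage has at most $m_ir_i$ packets, and their ranges are disjoint. Apply (5) to the intersection of each range with $I'$. Since $r_i\le r_{j_n-1}$ when $j_n>i$, we get
$$B(I'u)\le\frac{C_k}{m_i}\ell(I)+C_kr_ie_k(I')\le\frac{C_k}{m_i}\ell(I)+C_ke_{k+1}(I).$$
Together with (4), this yields
$$B(Iu)\le\frac{C_k}{m_i}\ell(I)+(C_k+3)e_{k+1}(I)+\sum_{n:\,j_n=i}N\ell_n(I).\tag{6}$$

Let $S'$ be a $k$-special sequence. Its types are distinct. If one of them is some $j_n$, then $S'$ has length $N$, because $\sigma$ is injective. So the last term of (6), averaged over the stages of $S'$, is at most $\ell(I)$. This proves (5) for $k+1$.

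*Step 2.* We have $\|u\|_0\le e_0\to0$. Assume that $\|u\|_k\to0$, and fix $i_0$. Let $S'$ be $k$-special and let $I$ be an interval. Call a stage of $S'$ *matched* if its type is one of the $j_n$.

An unmatched stage $B$ of type $i\le i_0$ satisfies $B(Iu)\le r_{i_0}\|u\|_k$. If its type exceeds $i_0$, then (6) gives $B(Iu)\le C_k/m_{i_0}+(C_k+3)e_{k+1}$.

Suppose there are matched stages, and let $j_n$ be the largest of their types. By injectivity of $\sigma$, both $S$ and $S'$ are $k$-special of length $N$, and they share their first $n-1$ stages. The matched stages are then exactly the first $n$ stages of $S'$.

The shared stages contribute at most $S(Iu)\le S(u)+2\|u\|_k$ to $S'(Iu)$, because $I$ cuts at most two packets. By (6), the $n$th stage contributes at most $N^{-1}(C_k+1+(C_k+3)e_{k+1})$.

These bounds are uniform in $S'$ and $I$. Hence $\limsup\|u\|_{k+1}\le C_k/m_{i_0}$. Let $i_0\to\infty$. ∎

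## 4. Rough sets

In this section, "open" means relatively $w$-open. A nonempty set $\mathcal V\subset\mathcal P$ is *$(k,\delta)$-rough*, where $\delta>0$, if each of its nonempty open subsets has $\|\cdot\|_k$-diameter greater than $\delta$. Such subsets are again $(k,\delta)$-rough. Put
$$c(k,\delta)=3^{-k}\delta/8.$$

**Lemma 4.** *Let $\mathcal V$ be $(k,\delta)$-rough, and let $n\ge0$ and $\varepsilon>0$. There is a finitely valued random pair $(x,\Phi)$, with $x\in\mathcal V$ and $\Phi$ a narrow $k$-packet with base $n$, such that*
$$\Phi(x)>c(k,\delta)\ \text{ always},\qquad \mathbb EH_\Phi(\gamma)\le\varepsilon\ \text{ for every }\gamma\in\Delta.$$

*Proof.* Write $c=c(k,\delta)$. Let $\mathcal R$ be the family of sets of at most $2^k$ nodes of level $n$. We construct nonempty open sets $U_s\subset\mathcal V$, indexed by finite sequences $s$ of signs, starting with $U_\emptyset=\mathcal V$.

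Given $U_s$, pass to an open subset on which $P_n$ varies by less than $\delta/2$ in $\|\cdot\|_k$. Roughness gives $x^\pm\in U_s$ with $\|Q_n(x^+-x^-)\|_k>\delta/2$. Apply Lemma 2, adjust the signs of the functionals, and add up those that have the same root set. We obtain a narrow $k$-packet $(\varphi_{s,R})_{R\in\mathcal R}$ whose sum $f_s$ satisfies $\langle f_s,x^+-x^-\rangle>4c$. Put
$$b_s=\tfrac12\langle f_s,x^++x^-\rangle,\qquad U_{s,\pm1}=\{x\in U_s:\pm(\langle f_s,x\rangle-b_s)>2c\}.$$

Choose $e$ uniformly in $\{\pm1\}^L$, and let $x$ be a preassigned point of $U_e$. Let $\Phi$ have the functionals
$$\varphi_R=\frac1L\sum_{l=1}^Le_l\,\varphi_{e|(l-1),R}\qquad(R\in\mathcal R).$$
This is a narrow $k$-packet. Since $\mathbb E[e_lb_{e|(l-1)}]=0$,
$$\mathbb E\Phi(x)\ge\frac1L\sum_l\mathbb E\big[e_l(\langle f_{e|(l-1)},x\rangle-b_{e|(l-1)})\big]>2c.$$

For fixed $\gamma$, the number $\hat\varphi_R(\gamma)$ is an average of $L$ martingale differences bounded by $2$. Thus $\mathbb EH_\Phi(\gamma)\le2|\mathcal R|/\sqrt L$.

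As $\Phi(x)\le2$, the event $\{\Phi(x)>c\}$ has probability at least $c/2$. Condition on this event and take $L$ large. ∎

**Lemma 5.** *Given $k$, $r$ and $c,\varepsilon>0$, there is $\varepsilon'>0$ with the following property. Let $\nu\ge0$ have mass at most $2$. Let $(x_l,\Phi_l)$, $1\le l\le r$, be independent finitely valued random pairs, where $x_l\in\mathcal P$ and the $\Phi_l$ are narrow $k$-packets with fixed successive ranges. Suppose that $\Phi_l(x_l)>c$ always and that $\mathbb EH_{\Phi_l}\le\varepsilon'$ on $\Delta$.*

*Then, for some outcome, one can delete functionals from each $\Phi_l$ to obtain packets $\Phi'_l$ with*
$$\sum_lH_{\Phi'_l}\le3\text{ on }D,\qquad\Phi_l'(x_l)>\frac c2,\qquad\int H_{\Phi'_l}\,d\Big(\nu+\sum_{l'\ne l}x_{l'}\Big)<\varepsilon.\tag{7}$$

*Proof.* Delete a functional of $\Phi_l$ if one of its roots $t$ satisfies $\sum_{l'<l}H_{\Phi_{l'}}(t)>1$.

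For a fixed node $t$ at the base level of $\Phi_l$, this sum does not change when $t$ is replaced by any extension in $D\cup\Delta$. So it exceeds $1$ with probability at most $r\varepsilon'$, independently of $(x_l,\Phi_l)$. Each functional has at most $2^k$ roots, and $\Phi_l(x_l)\le 2$. Therefore
$$\mathbb E[\Phi_l(x_l)-\Phi'_l(x_l)]\le2^{k+1}r\varepsilon'.$$
By independence and $H_{\Phi_l'}\le H_{\Phi_l}$, the integral in (7) has expectation at most $(r+1)\varepsilon'$. If $\varepsilon'$ is small, Markov's inequality gives an outcome that satisfies the last two conditions for all $l$.

For the first condition, fix $t\in D$ and let $l$ be the last index with $H_{\Phi'_l}(t)>0$, if there is one. Then $t$ extends a root of a surviving functional of $\Phi_l$. So the earlier heights at $t$ sum to at most $1$, while $H_{\Phi'_l}(t)\le2$. ∎

**Lemma 6.** *Let $U_1,\dots,U_r$ be $(k,\delta)$-rough, let $(p_l)$ be a probability vector, and let $n\ge0$. There are $x_l\in U_l$ with*
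$$\Big\|Q_n\sum_lp_lx_l\Big\|_{k+1}>c(k,\delta)/7.$$

*Proof.* Write $c=c(k,\delta)$. Apply Lemma 4 to $U_1,\dots,U_r$ in turn, with successive ranges beyond any prescribed level. Then apply Lemma 5 with $\nu=0$ and small $\varepsilon$. We get points $x_l\in U_l$ and a $k$-window $W=(\Phi_l'/3)_l$ of size $r$ with
$$W\Big(\sum_lp_lx_l\Big)\ge\frac c6-\frac{r\varepsilon}3>\frac c7.$$
Shrink the $U_l$ to open neighbourhoods of the $x_l$ so that the value exceeds $c/7$ for every choice of points in them. Then repeat.

Every type $j$ in a special sequence of length $r$ satisfies $r_j\ge j\ge r$. We can therefore produce in this way all the windows of a $k$-special sequence $S$ of length $r$ lying beyond level $n$. Points of the final sets $U_l$ satisfy $S(\sum_lp_lx_l)>c/7$. ∎

The next result is the main property of the norm. It provides small perturbations whose restrictions to the pieces of a partition are large.

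**Proposition 7.** *Let $\mathcal V\subset K$ be convex and $(k,\delta)$-rough, and put $c=c(k,\delta)$. Let $A_1,\dots,A_q$ be a clopen partition of $\Delta$ such that*
$$|x-x'|(A_i)\le2^{-k-4}c\qquad(x,x'\in\mathcal V,\ i\le q).\tag{8}$$
*Then for every $y\in\mathcal V$ and $\varepsilon>0$ there is $y'\in\mathcal V$ with*
$$\|y'-y\|<\varepsilon,\qquad\sum_i\|1_{A_i}(y'-y)\|_{k+1}>c/50.$$

*Proof. Step 1: one window.* Let $U\subset\mathcal V$ be open and convex, and let $x\in U$, $r\ge1$ and $\eta>0$. We find

- a point $x'\in U$,
- a $k$-window $W$ of size $r$, and
- vectors $v_1,\dots,v_r$ supported on successive finite intervals, with $M(v_l)\le4$,

such that $W$ and the $v_l$ lie beyond any prescribed level, and
$$\Big\|x'-x-\frac1r\sum_lv_l\Big\|<\eta,\tag{9}$$
$$W(x'-y)<\eta,\qquad\sum_iW\big(1_{A_i}(x'-y)\big)>\frac c{50}.\tag{10}$$

Fix a small $\varepsilon_1\in(0,c/4)$, and take the corresponding $\varepsilon'$ from Lemma 5. Choose $n_1$ beyond the prescribed level, so large that each cylinder of level $n_1$ lies in a single $A_i$.

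Given $n_l$, apply Lemma 4, with base $n_l$ and bound $\varepsilon'$, to the rough set
$$\{v\in U:\|P_{n_l}(v-x)\|<\eta/2\}.$$
This gives a random pair $(x_l,\Phi_l)$. It takes finitely many values, and $x_l-x\in X$. So we can choose $n_{l+1}$ such that $\Phi_l$ may be given the range $I_l=(n_l,n_{l+1}]$, and $\|Q_{n_{l+1}}(x_l-x)\|<\eta/2$ always.

Take these pairs independent and apply Lemma 5 with $\nu=x+y$. For the resulting outcome, put
$$x'=\frac1r\sum_lx_l,\qquad v_l=I_l(x_l-x).$$
Then $x'\in U$, $M(v_l)\le 4$, and (9) holds.

Fix $l$. Write $z=x_l-x$ and $z_i=1_{A_i}z$, and let $(\varphi_\alpha)$ be the functionals of $\Phi_l'$. Change their signs so that $a_\alpha=\langle\varphi_\alpha,z\rangle\ge0$. By (1) and (7),
$$a:=\sum_\alpha a_\alpha>c/2-\varepsilon_1>c/4.$$
For a probability vector $(p_\alpha)$, let $\Psi_l$ consist of the functionals
$$\psi_{\alpha\beta}=\tfrac16(p_\alpha\varphi_\beta-p_\beta\varphi_\alpha),$$
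with roots $R_\alpha\cup R_\beta$. Its width is at most $2^{k+1}$. Also $\Psi_l\le\Phi'_l/3$ and $H_{\Psi_l}\le H_{\Phi'_l}/3$.

First take $p_\alpha=a_\alpha/a$. Then $\Psi_l(z)=0$. Put $\theta_i=a^{-1}\sum_\alpha\langle\varphi_\alpha,z_i\rangle$. By (3) and (8),
$$|\theta_i|\le2|z|(A_i)/a\le2^{-k-1}.$$
For each $\beta$, the cylinders of the roots of $\varphi_\beta$ meet at most $2^k$ of the sets $A_i$. Let $G_\beta$ be the set of these indices. Then $\sum_{i\in G_\beta}\langle\varphi_\beta,z_i\rangle=a_\beta$, and hence
$$6\sum_{i\in G_\beta}\sum_\alpha\langle\psi_{\alpha\beta},z_i\rangle=a_\beta\Big(1-\sum_{i\in G_\beta}\theta_i\Big)\ge\frac{a_\beta}2.$$
Summing over $\beta$ gives $\sum_i\Psi_l(z_i)\ge a/12>c/48$.

Now replace $(p_\alpha)$ by a nearby rational probability vector. Then $\Psi_l$ is a $k$-packet with
$$\Psi_l(z)<\varepsilon_1,\qquad\sum_i\Psi_l(z_i)>c/48.$$

By (7), $W=(\Psi_1,\dots,\Psi_r)$ is a $k$-window. For each $l$,
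$$\Big|x'-y-\frac{x_l-x}r\Big|\le x+y+\sum_{l'\ne l}x_{l'}.$$
Using (1) and (7), and summing over $l$, we obtain
$$W(x'-y)\le(r+1)\varepsilon_1,\qquad\sum_iW\big(1_{A_i}(x'-y)\big)\ge\frac c{48}-r\varepsilon_1.$$
This proves (10) if $\varepsilon_1$ is small enough.

*Step 2: a special sequence.* Fix $N$, and start with $x=y$ and $U=\mathcal V$. We build a $k$-special sequence $S$ of length $N$, one window at a time. For each window apply Step 1 beyond all levels used so far, with $r=r_j$, where $j$ is the type that $\sigma$ prescribes for the current stage. Choose the errors $\eta$ to have sum less than $1/N$.

After each window, replace $x$ by $x'$. Replace $U$ by a smaller open convex neighbourhood of $x'$ on which (10) holds throughout. This is possible because the expressions in (10) are $w$-continuous in $x'$.

Let $y'$ be the final point. It satisfies (10) for every window of $S$. Hence
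$$S(y'-y)<1/N,\qquad\sum_iS\big(1_{A_i}(y'-y)\big)>c/50.$$
The second inequality gives the required lower bound.

By (9), $\|y'-y-4u\|<1/N$ for some $u$ of shape $S$. Since $S\le2^{k+2}\|\cdot\|$, we have $S(u)\to0$ as $N\to\infty$. Lemma 3 now gives $\|y'-y\|_j\to0$ for each $j$. These norms are at most $4$, so $\|y'-y\|\to0$. ∎

## 5. Divergent trees

A *tree in $K$* is a family $(x_s)_{s\in D}\subset K$ with $x_s=\frac12(x_{s0}+x_{s1})$. Fix one, and put $\mu=x_\emptyset$. Let $(\Omega,\mathbb P)$ be $\{0,1\}^{\mathbb N}$ with the fair coin measure. By scalar martingale convergence,
$$\xi(\omega)=w\text{-}\lim_nx_{\omega|n}\in\mathcal P$$
exists almost surely.

For $g\in L^1(\Omega)$, define a measure $Tg$ by $Tg(E)=\int g(\omega)\,\xi(\omega)(E)\,d\mathbb P$. Then $\|Tg\|_{\rm var}\le\|g\|_1$, and
$$T1_{[s]}=2^{-|s|}x_s=h_s\mu$$
for a Borel function $h_s:\Delta\to[0,1]$. Let $\mathcal G$ be the $\sigma$-field generated by the $h_s$. By approximation in $L^1$, every $Tg$ lies in $X$ and has a $\mathcal G$-measurable density with respect to $\mu$.

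For a finite measurable partition of unity $\mathbf p=(p_a)$ on $\Omega$, and for $f\in L^1(\mu)$, put
$$V_f(\mathbf p)=\sum_a\Big\|f\cdot\Big(Tp_a-\Big(\int p_a\Big)\mu\Big)\Big\|,\qquad 
o(f)=\lim_{\varepsilon\downarrow0}\ \sup\{V_f(\mathbf p):V_1(\mathbf p)<\varepsilon\}.$$
Then $o$ is a seminorm, $o(1)=0$, and $o(f)\le4\|f\|_{L^1(\mu)}$ by (3).

For bounded $f$, the quantity $V_f(\mathbf p)$ is $L^1$-continuous in $\mathbf p$. So $o(f)$ can be computed from the countably many partitions of unity whose members are locally constant and rational-valued.

**Proposition 8.** *If $\mathbb P(\xi\notin X)>0$, then $o(f)>0$ for some finite product $f$ of the functions $h_s$.*

*Proof.* Suppose not. Polynomials in the bounded functions $h_s$ are dense in $L^1(\mathcal G,\mu)$, so $o$ vanishes on this space.

Choose $k$ and $\delta>0$ such that $\Omega_0=\{\tau_k(\xi)>\delta\}$ has probability $\theta>0$. Put
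$$c=c(k,\delta),\qquad\delta'=\theta c/8,\qquad c'=c(k+1,\delta').$$
Let $\mathcal D_0$ be the set of probability densities on $\Omega$ that equal $1$ off $\Omega_0$. Give it the weak topology of $L^1$.

*Step 1: if $\mathcal D\subset\mathcal D_0$ is nonempty and relatively open, then $T\mathcal D$ is $(k+1,\delta')$-rough.*

The map $T$ is weak-to-$w$ continuous. So it suffices to find, in any neighbourhood of a given $g\in\mathcal D_0$, a density $g'$ with $\|Tg'-Tg\|_{k+1}>\delta'$.

Approximate the test functions of the neighbourhood uniformly by simple functions. This gives a partition $B_1,\dots,B_r$ of $\Omega_0$ into sets of positive measure such that the neighbourhood contains every $g'\in\mathcal D_0$ with the same integrals as $g$ over the $B_l$.

Let $L_l\subset\mathcal P$ be the support of the law of $\xi$ on $B_l$. We check that $L_l$ is $(k,\delta)$-rough. Suppose that a nonempty open $U\subset L_l$ has diameter at most $\delta$. The set $B=B_l\cap\{\xi\in U\}$ has positive measure. For $\omega\in B$, convexity and lower semicontinuity give
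$$\|\xi(\omega)-T1_B/\mathbb P(B)\|_k\le\delta.$$
Since $T1_B\in X$, this implies $\tau_k(\xi(\omega))\le\delta$, a contradiction.

Choose $n$ with $\|Q_nT(g1_{\Omega_0})\|_{k+1}<\theta c/56$, and put $p_l=\theta^{-1}\int_{B_l}g$. Lemma 6 gives $y_l\in L_l$ with $\|Q_n\sum_lp_ly_l\|_{k+1}>c/7$.

Each $y_l$ is a $w$-limit of measures $Tg_l$, where $g_l$ is a probability density on $B_l$. By lower semicontinuity, we may replace the $y_l$ by such measures. Then $g'=1_{\Omega\setminus\Omega_0}+\theta\sum_lp_lg_l$ lies in the neighbourhood, and
$$\|Tg'-Tg\|_{k+1}>\theta c/7-\theta c/56=\delta'.$$

*Step 2: a partition.* Put
$$\varepsilon_0=2^{-k-5}c',\qquad\beta=2^{-k-3}c'/50.$$
Choose a finite $\mathcal G$-measurable partition $(E_i)$ of $\Delta$ in which each set either is an atom of $(\mathcal G,\mu)$ or has measure less than $\varepsilon_0/4$. Choose a clopen partition $(A_i)$ with
$$\sum_i\mu(A_i\triangle E_i)<\tfrac14\min(\varepsilon_0,\beta).$$
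Since $o(1_{E_i})=0$, we have
$$\sum_io(1_{A_i})<\beta.\tag{11}$$

For a Borel set $E$, the map $g\mapsto Tg(E)$ is weakly continuous. Hence, on every sufficiently small open convex neighbourhood $\mathcal D$ of $1$ in $\mathcal D_0$:

- $Tg(A_i\triangle E_i)<\varepsilon_0/4$ for all $i$;
- $Tg(E_i)<\varepsilon_0/4$ if $E_i$ is not an atom;
- $|Tg(E_i)-\mu(E_i)|<\varepsilon_0/4$ if $E_i$ is an atom.

On an atom, $Tg$ is a constant multiple of $\mu$. Thus, for $g,g'\in\mathcal D$ and all $i$, we have $|Tg-Tg'|(E_i)<\varepsilon_0/2$, and so $|Tg-Tg'|(A_i)<\varepsilon_0$. Therefore Proposition 7 applies to $T\mathcal D$, with parameters $(k+1,\delta')$ and with $y=\mu$.

*Step 3: a contradiction.* Fix $\varepsilon>0$. By Step 2, and since $\|\cdot\|\ge2^{-k-3}\|\cdot\|_{k+2}$, the function $1$ lies in the weak closure of the set of densities $g$ with
$$\|Tg-\mu\|<\varepsilon,\qquad\sum_i\|1_{A_i}(Tg-\mu)\|>\beta.$$
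By Mazur's theorem, some convex combination $\bar g=\sum_at_ag_a$ of such densities satisfies $\|\bar g-1\|_1<\varepsilon$.

Put $p_a=t_ag_a/\bar g$ where $\bar g>0$, and $p_a=t_a$ elsewhere. This is a partition of unity, and $\sum_a|p_a-t_ag_a|=|1-\bar g|$. By (3),
$$V_1(\mathbf p)<5\varepsilon,\qquad\sum_iV_{1_{A_i}}(\mathbf p)>\beta-4\varepsilon.$$
Letting $\varepsilon\to0$ contradicts (11). ∎

## 6. Stable distributions

Fix a nonempty closed convex set $C\subset K$, with the norm topology. The set
$$Z=\{(x,z)\in C\times X:x\pm z\in C\}$$
is closed and convex, and it contains $C\times\{0\}$.

We use the following form of the Jankov–von Neumann selection theorem [BS, Propositions 7.47 and 7.50]. If $G:Z\to\mathbb R$ is bounded and Borel, then
$$F(x)=\inf\{G(x,z):(x,z)\in Z\}$$
is universally measurable. Moreover, for each $\varepsilon>0$ there is a universally measurable $\zeta:C\to X$ with $(x,\zeta(x))\in Z$ and $G(x,\zeta(x))\le F(x)+\varepsilon$. We also use that compositions of universally measurable maps are universally measurable.

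Suppose in addition that $G$ is convex and lower semicontinuous. If $x'$ is a random point of $C$ and $x=\mathbb E[x'\mid\mathcal F]$, then
$$\mathbb EF(x)\le\mathbb EF(x').\tag{12}$$
Indeed, $z=\mathbb E[\zeta(x')\mid\mathcal F]$ satisfies $(x,z)\in Z$, and Jensen's inequality applies to $G$.

For a locally constant $a:\Delta\to\mathbb Q$ and a finitely supported rational vector $v$, define
$$F_{a,v}(x)=\inf\{\|z-ax\|_{\rm var}+\|z-v\|:(x,z)\in Z\}.$$
There are countably many of these functions, and (12) holds for each.

A *dilation* of a Borel probability $\pi$ on $C$ is a pair $(x,x')$ of random points of $C$ such that $x$ has law $\pi$ and $\mathbb E[x'\mid x]=x$. Its *cost* is $\mathbb E\|x'-x\|$. Call $\pi$ *stable* if, for each $F=F_{a,v}$,
$$\lim_{\varepsilon\downarrow0}\ \sup\{\mathbb EF(x')-\mathbb EF(x):(x,x')\text{ is a dilation of }\pi\text{ of cost}<\varepsilon\}=0.$$

**Lemma 9.** *Every $x_0\in C$ is the barycentre of a stable probability on $C$.*

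*Proof.* List the functions $F_{a,v}$ as $F_1,F_2,\dots$, with each occurring infinitely often. We construct a Markov martingale $x_0,x_1,\dots$, starting with $b_1=1$.

Given the law of $x_{j-1}$ and $b_j>0$, consider all its dilations of cost less than $b_j$. Choose one, $(x_{j-1},x_j)$, for which $\mathbb EF_j(x_j)$ is within $1/j$ of the supremum. Let $c_j$ be its cost, and put $b_{j+1}=(b_j-c_j)/3$.

Then $\sum_{i>j}c_i\le(b_j-c_j)/2$. So the martingale converges in $L^1(X)$ to a random point $x$ of $C$ with mean $x_0$. Let $\pi$ be its law.

Let $(x,x')$ be a dilation of $\pi$ of cost less than $b_{j+1}$. Realize $x'$ conditionally independently of the martingale, given $x$. Then $(x_{j-1},x')$ is a dilation of cost less than $b_j$. By the choice of $x_j$ and by (12),
$$\mathbb EF_j(x')\le\mathbb EF_j(x_j)+1/j\le\mathbb EF_j(x)+1/j.$$
Each function occurs for arbitrarily large $j$, so $\pi$ is stable. ∎

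Fix a stable $\pi$. For a bounded Borel function $f$ on $C\times\Delta$, write $f_x=f(x,\cdot)$ and put
$$\rho_f(\varepsilon)=\sup\{\mathbb E\|f_x\cdot(x'-x)\|:(x,x')\text{ is a dilation of }\pi\text{ of cost}<\varepsilon\}.$$
Call $f$ *tame* if $\rho_f(\varepsilon)\to0$ as $\varepsilon\to0$. The tame functions form a vector space containing the constants.

**Lemma 10.** *Let $h$ be a bounded Borel function on $C\times\Delta$ such that $x\pm h_xx\in C$ for all $x\in C$. If $f$ is tame, then so is $hf$.*

*Proof.* Assume $|f|\le1$, and fix $\eta>0$. For each $x$, the locally constant rational functions are dense in $L^1(x)$, and $h_xx\in X$. So there is a finitely valued Borel map $x\mapsto(a_x,v_x)$ with
$$\mathbb E\big(\|(h_x-a_x)x\|_{\rm var}+\|h_xx-v_x\|\big)<\eta.$$
In particular, $\mathbb EF_{a_x,v_x}(x)<\eta$.

Let $(x,x')$ be a dilation of cost less than $\eta$. Replacing $x'$ by $x$ outside a level set of $(a_x,v_x)$ gives a dilation of no greater cost. Apply stability to each of these finitely many dilations. If the cost of $(x,x')$ is small enough, we get $\mathbb EF_{a_x,v_x}(x')<\eta$.

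By measurable selection, there is a function $z'$ of $(x,x')$ with $x'\pm z'\in C$ and
$$\mathbb E\big(\|z'-a_xx'\|_{\rm var}+\|z'-v_x\|\big)<\eta.$$
Since $x'$ is a positive measure with conditional mean $x$,
$$\mathbb E\|(h_x-a_x)x'\|_{\rm var}=\mathbb E\|(h_x-a_x)x\|_{\rm var}<\eta.$$
Therefore
$$\mathbb E\|z'-h_xx'\|_{\rm var}<2\eta.\tag{13}$$

Let $(x'',z'')$ be a conditionally independent copy of $(x',z')$, given $x$. Put
$$y=\tfrac12(x'+z')+\tfrac12(x''-z'')\in C.$$
Then $(x,y)$ is a dilation. Its cost is less than $2\eta$, because $\mathbb E\|z'-z''\|<2\eta$. From
$$z'-z''=2(y-x)-(x'-x)-(x''-x)$$
we get $\mathbb E\|f_x(z'-z'')\|\le4\rho_f(2\eta)$.

Jensen's inequality, (3) and (13) now give
$$\mathbb E\|f_xh_x(x'-x)\|\le\mathbb E\|f_xh_x(x'-x'')\|\le4\rho_f(2\eta)+8\eta.$$
The right side tends to $0$ with $\eta$. ∎

## 7. Proof of the theorem

By Lemma 1, it remains to prove that $K$ has IRP. Let $C\subset K$ be closed and convex, and let $x_0\in C$. By Lemma 9, choose a stable $\pi$ with barycentre $x_0$.

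**A greedy tree.** For $t\in D$, put
$$\kappa_t(x)=\sup\{z(t):x\pm z\in C\}\ge0.$$
These functions are universally measurable. A point $x$ is extreme in $C$ if and only if they all vanish at $x$.

Let $(t_n)_{n\ge0}$ list every node infinitely often. Choose universally measurable maps $\zeta_n$ with
$$x\pm\zeta_n(x)\in C,\qquad\zeta_n(x)(t_n)\ge\kappa_{t_n}(x)-2^{-n}.$$
For each $x\in C$, define a tree in $C$ by
$$x_\emptyset=x,\qquad x_{s0}=x_s+\zeta_{|s|}(x_s),\qquad x_{s1}=x_s-\zeta_{|s|}(x_s).$$
Replace this tree by the constant tree for $x$ in a suitable Borel $\pi$-null set. All the maps $x\mapsto x_s$ are then Borel. We write $\xi_x$, $T_x$ and $o_x$ for the objects of Section 5 attached to the tree with root $x$.

**Products of its densities are tame.** With $0/0=0$, the formula
$$h_s(x,\gamma)=\limsup_n\frac{2^{-|s|}x_s[\gamma|n]}{x[\gamma|n]}$$
defines a Borel function with values in $[0,1]$. For each $x$, it is a density of $2^{-|s|}x_s$ with respect to $x$.

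Put $p=2^{-|s|}$. Then
$$x+p(x_s-x)=(1-p)x+px_s,\qquad x-p(x_s-x)=px+p\sum_{|s'|=|s|,\ s'\ne s}x_{s'}.$$
Both points lie in $C$, so Lemma 10 applies to $h=h_s-p$. By induction, every finite product of the $h_s$ is tame.

**The tree converges.** Let $f$ be such a product. We claim that $o_x(f_x)=0$ for $\pi$-almost every $x$.

The function $x\mapsto o_x(f_x)$ is Borel, because it can be computed from countably many locally constant rational partitions of unity. Suppose it exceeds some $\eta>0$ on a Borel set $B$ with $\pi(B)>0$. Given $\varepsilon>0$ and $x\in B$, take the first such partition $\mathbf p$, in a fixed enumeration, with $V_1(\mathbf p)<\varepsilon$ and $V_{f_x}(\mathbf p)>\eta$. Given $x\in B$, let
$$x'=\frac{T_xp_a}{\int p_a}\quad\text{with probability }\int p_a,$$
and let $x'=x$ off $B$.

Each value of $x'$ is a finite convex combination of the $x_s$, so it lies in $C$. Thus $(x,x')$ is a dilation of cost less than $\varepsilon$, and $\mathbb E\|f_x(x'-x)\|\ge\eta\,\pi(B)$. This contradicts tameness and proves the claim.

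There are only countably many products. By Proposition 8, the random measure $\xi=\xi_x(\omega)$ therefore lies in $X$ almost surely for $\pi\otimes\mathbb P$.

The coordinates generate the Borel $\sigma$-field of $X$, so $\xi$ is Bochner integrable. Put $\xi_n=x_{\omega|n}$. Comparing coordinates shows that $\xi_n=\mathbb E[\xi\mid x,\omega|n]$. Hence $\xi_n\to\xi$ in norm, almost surely and in $L^1(X)$. In particular, $\xi\in C$ almost surely, and $\mathbb E\xi=x_0$.

**The limit is extreme.** Fix $t\in D$, and apply (12) with $G(x,z)=-z(t)$. Whenever $t_n=t$,
$$\mathbb E\kappa_t(\xi)\le\mathbb E\kappa_t(\xi_n)\le\mathbb E|\xi_{n+1}(t)-\xi_n(t)|+2^{-n}.$$
The right side tends to $0$. So almost surely $\kappa_t(\xi)=0$ for every $t$, which means that $\xi\in\operatorname{ext}C$.

The law of $\xi$ is thus a Borel probability with barycentre $x_0$, carried by the universally measurable set $\operatorname{ext}C$. Hence $K$ has IRP, and therefore KMP. ∎

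## References

[Al] R. J. Aliaga, *Lipschitz-free spaces and purely 1-unrectifiable metric spaces*, arXiv:2606.02918.

[AD1] S. A. Argyros and I. Deliyanni, *Representations of convex nondentable sets*, Pacific J. Math. 155 (1992), 29–70.

[AD2] S. A. Argyros and I. Deliyanni, *Non dentable sets in Banach spaces with separable dual*, arXiv:math/9201222.

[AM] S. A. Argyros and P. Motakis, *A dual method of constructing hereditarily indecomposable Banach spaces*, Positivity 20 (2016).

[BS] D. P. Bertsekas and S. E. Shreve, *Stochastic Optimal Control: The Discrete Time Case*, Academic Press, 1978.

[BT] J. Bourgain and M. Talagrand, *Dans un espace de Banach réticulé solide, la propriété de Radon–Nikodým et celle de Krein–Milman sont équivalentes*, Proc. Amer. Math. Soc. 81 (1981), 93–96.

[Bo] R. D. Bourgin, *Geometric Aspects of Convex Sets with the Radon–Nikodým Property*, Lecture Notes in Math. 993, Springer, 1983.

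[C] G. Cassese, *Conglomerability and the representation of linear functionals*, arXiv preprint, 2015.

[E] G. A. Edgar, *A noncompact Choquet theorem*, Proc. Amer. Math. Soc. 49 (1975), 354–358.

[GM] W. T. Gowers and B. Maurey, *The unconditional basic sequence problem*, J. Amer. Math. Soc. 6 (1993), 851–874.

[HM] R. E. Huff and P. D. Morris, *Dual spaces with the Krein–Milman property have the Radon–Nikodým property*, Proc. Amer. Math. Soc. 49 (1975), 104–108.

[L] G. López, *RNP and KMP are incomparable properties in noncomplete spaces*, Acta Math. Univ. Comenianae 65 (1996), 171–173.

[LM] G. López-Pérez and R. Medina, *The equivalence between CPCP and strong regularity under Krein–Milman property*, arXiv:2305.18976.

[MR] B. Maurey and H. P. Rosenthal, *Normalized weakly null sequence with no unconditional subsequence*, Studia Math. 61 (1977), 77–98.

[PP] P. D. Pavlakos and M. Petrakis, *On the structure of non-dentable subsets of $C(\omega^{\omega^k})$*, arXiv:1103.0366.

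[S1] W. Schachermayer, *For a Banach space isomorphic to its square the Radon–Nikodým property and the Krein–Milman property are equivalent*, Studia Math. 81 (1985), 329–339.

[S2] W. Schachermayer, *The Radon–Nikodým property and the Krein–Milman property are equivalent for strongly regular sets*, Trans. Amer. Math. Soc. 303 (1987), 673–687.
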